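\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage{hyperref}

\newlist{enumroman}{enumerate}{1}
\setlist[enumroman]{font=\normalfont,label=(\roman*),leftmargin=0.3in}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\let\newterm\emph
\let\epsilon\varepsilon
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title[The exponent for computing homotopy groups]{Twisted Eilenberg--Zilber contractions\\and the exponent for computing homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $n$-th homotopy group of a $c$-connected simplicial complex with $N$ simplices can be computed in time $f(n)\,N^{O(n/c)}$. Under the exponential time hypothesis, this exponent is optimal up to a constant factor. In particular, computing stable homotopy groups, or homotopy classes of maps in the stable range, is fixed-parameter tractable. The proof applies Shih's perturbation of the Eilenberg--Zilber contraction to free Lie rings, which allows us to discard most of Kan's loop group.
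\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected simplicial complex with $N$ simplices. In 1957, E.~H.~Brown~\cite{Brown:1957} proved that the homotopy groups of $X$ are computable. Building on the effective homology of Sergeraert and his collaborators~\cite{RubioSergeraert}, \v{C}adek--Kr\v{c}\'al--Matou\v{s}ek--Vok\v{r}\'inek--Wagner~\cite{CKMVW} showed that for fixed $n$ one can compute $\pi_{n}(X)$ in time polynomial in $N$. They give no bound for the degree of this polynomial, and they suggest a finer analysis of the running time \cite[Sec.~1]{CKMVW}. (For Brown's original algorithm see Allen~\cite{Allen}.)

The degree is not expected to be bounded. Anick~\cite{Anick:1989} proved that the problem is \#P-hard if $n$ is part of the input, and Matou\v{s}ek~\cite{Matousek} that it is W[1]-hard for the parameter $n$. The latter reduction detects $k$-cliques in degrees of order $k^{2}$. Under the exponential time hypothesis (ETH) it therefore leads to a lower bound of order $\sqrt{n}$ for the exponent of $N$.

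We determine this exponent up to a constant factor, assuming ETH for the lower bound. The answer depends on the connectivity of $X$. For $1\le c<n$ we set
\begin{equation}
  \label{eq:def-m}
  m=\Bigl\lfloor\frac{n-1}{c}\Bigr\rfloor .
\end{equation}
This is the greatest possible length of a non-zero Whitehead product of degree at most $n$ in a $c$-connected space. In upper bounds, all constants implied by the $O$-notation are absolute.

\begin{theorem}
  \label{thm:main}
  There is an algorithm that, given $1\le c<n$ and a $c$-connected simplicial complex $X$ with $N$ simplices, computes the isomorphism types of the groups $\pi_{2}(X)$, \dots, $\pi_{n}(X)$ in time
  \begin{equation*}
    2^{2^{O(n)}}\,N^{O(m)}.
  \end{equation*}
\end{theorem}

As in~\cite{CKMVW}, the algorithm does not verify the connectivity assumption.

\begin{theorem}
  \label{thm:lower}
  If ETH holds, then there is a $\gamma>0$ with the following property. Fix $1\le c<n$ and $e\ge1$. If the ranks of $\pi_{2}(X)$, \dots, $\pi_{n}(X)$ can be computed in time at most a constant times $N^{e}$ for all $c$-connected $X$ of dimension at most $2c+2$, then $e\ge\gamma\,m$.
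\end{theorem}

In the stable range we have $m=1$, so that the exponent does not grow at all. This extends to the groups of homotopy classes $[Y,X]$, which were shown to be computable in~\cite{CKMSVW}, and in polynomial time for fixed dimension in~\cite{CKMVW}.

\begin{theorem}
  \label{thm:stable}
  Let $X$ and $Y$ be non-empty simplicial complexes with at most $N$ simplices, and let $n\ge1$. The following abelian groups can be computed in time $2^{2^{O(n)}}N^{O(1)}$:
  \begin{enumroman}
  \item the stable homotopy group $\pi_{n}^{s}(X)$,
  \item the group $[Y,X]$, provided that $X$ is $n$-connected and $\dim Y\le 2n$.
  \end{enumroman}
\end{theorem}

One step of our proof resembles the method by which Franz~\cite{Franz} identified Szczarba's twisting cochain. Following Shih~\cite{Shih}, he regards a twisted Cartesian product as a perturbation of the untwisted one and transfers the perturbation along an Eilenberg--Zilber contraction. He then controls the result through the simplicial operators that make up the contraction. We use Shih's method with free Lie rings in place of chain groups. Since the contraction acts on each factor separately, it preserves the set of factors occurring in a Lie bracket. It can therefore be restricted to brackets involving many factors, and these turn out to carry no homotopy in low degrees.

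By a theorem of Curtis, $\pi_{n}(X)$ can be read off from the nilpotent quotient of class $2^{n}$ of Kan's loop group. This quotient involves up to about $N^{2^{n}}$ basic commutators. After thickening the loop group, we can use the observation just made to kill all commutators except those supported near at most $m$ simplices of $X$. The thickening is a strict version of Goodwillie's construction $T_{m}$ \cite[Sec.~1]{Goodwillie}, and the restriction to $m$ neighbourhoods is modelled on Weiss's calculus~\cite{Weiss}. We do not use results from either theory.

Section~\ref{sec:prelim} collects the facts we need. Shih's method is applied to Lie rings in Section~\ref{sec:twisted} and to the loop group in Section~\ref{sec:small}. In Section~\ref{sec:nilpotent} we compute in nilpotent groups with an exponent independent of the class. The upper bounds are proved in Section~\ref{sec:algorithm} and the lower bound in Section~\ref{sec:lower}.

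\section{Preliminaries}
\label{sec:prelim}

\subsection{Contractions}

For a simplicial abelian group $B$ we write $C(B)$ for the normalized complex, that is, the quotient of $B$ by the degenerate elements. Its homology is $\pi_{*}(B)$. A simplicial group is \newterm{$d$-connective} if its homotopy groups vanish in degrees less than $d$. Tensor products of simplicial abelian groups are taken dimensionwise. If $B$ and $B'$ are dimensionwise free and $d$- and $d'$-connective, respectively, then $B\otimes B'$ is $(d+d')$-connective.

A \newterm{contraction} $(f,g,h)$ of a complex $C$ onto a complex $C'$ consists of chain maps $f\colon C\to C'$ and $g\colon C'\to C$ and a homotopy $h$ on $C$ such that
\begin{equation}
  fg=1,\quad gf=1+dh+hd,\quad fh=0,\quad hg=0,\quad hh=0.
\end{equation}
Its composition with a contraction $(f',g',h')$ of $C'$ is $(f'f,\,gg',\,h+gh'f)$. Let $d+\delta$ be another differential on $C$ such that each element is killed by a power of $\delta h$. The \newterm{basic perturbation lemma} \cite{Shih}, \cite[Sec.~3]{Gugenheim} states that $(C,d+\delta)$ contracts onto the graded group $C'$ with the differential
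\begin{equation}
  \label{eq:bpl}
  d+\sum_{i\ge0}f\,(\delta h)^{i}\,\delta\,g .
\end{equation}

We use the Eilenberg--Zilber contraction $(AW,\nabla,\tilde H)$ of \cite[Sec.~4]{Franz}; the classical one would also do. All three maps are linear combinations of pairs of simplicial operators. Hence they define, for any bisimplicial abelian group, a natural contraction of the normalized complex of the diagonal onto the normalized total complex. Indeed, the required identities hold for the external products of $\Z[\Delta^{p}]$ and $\Z[\Delta^{q}]$, and every bisimplicial abelian group is a quotient of a sum of these. By iteration we get such a contraction for any number of simplicial directions.

\subsection{The loop group}

We write $L(A)=\bigoplus_{k\ge1}L^{k}(A)$ for the free Lie ring on a free abelian group $A$, and $F=\Gamma_{1}F\supset\Gamma_{2}F\supset\cdots$ for the lower central series of a group $F$.

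Let $F$ be free on a finite set of letters, and let $I\subset\Z[F]$ be the augmentation ideal. The following facts are due to Magnus and Witt \cite[Ch.~5]{MKS}. The ring $\Z[F]/I^{r+1}$ has a basis consisting of the \newterm{words}
\begin{equation}
  (\ell_{1}-1)\cdots(\ell_{k}-1),\qquad 0\le k\le r,
\end{equation}
where the $\ell_{i}$ are letters. The set $\{\ell_{1},\dots,\ell_{k}\}$ is the \newterm{support} of the word. There is a natural isomorphism $\Gamma_{k}F/\Gamma_{k+1}F=L^{k}(F^{\mathrm{ab}})$. For $g\in\Gamma_{k}F$ one has $g-1\in I^{k}$, and its class in $I^{k}/I^{k+1}=(F^{\mathrm{ab}})^{\otimes k}$ is the Lie element corresponding to $g$.

Let $X$ be a reduced simplicial set. Kan's loop group $\Omega X$ is generated in degree $q$ by the symbols $\tau(x)$ with $x\in X_{q+1}$, subject only to $\tau(s_{0}y)=1$. Its structure maps are
\begin{equation}
  \label{eq:kan}
  \partial_{0}\tau(x)=\tau(\partial_{0}x)^{-1}\tau(\partial_{1}x),\quad
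  \partial_{i}\tau(x)=\tau(\partial_{i+1}x),\quad
  s_{j}\tau(x)=\tau(s_{j+1}x)
\end{equation}
for $i\ge1$ and $j\ge0$. It is a model for the loop space of $X$, and its abelianization $A$ satisfies $\pi_{q}(A)=H_{q+1}(X)$, see~\cite{Kan}. If $X$ is simply connected, then Curtis's connectivity theorem~\cite{Curtis} implies that
\begin{equation}
  \label{eq:curtis}
  \text{$\Gamma_{k}\,\Omega X$ is $n$-connective for $k>2^{n}$.}
\end{equation}

\subsection{Linear algebra}

The \newterm{height} of a rational vector is the largest number of bits in the numerator or denominator of an entry. Hermite and Smith normal forms of integer matrices, together with the transformation matrices, can be computed in polynomial time~\cite{KannanBachem}. If a sublattice of $\Z^{M}$ is generated by vectors of height at most $b$, then the height of its Hermite basis is polynomial in $M$ and $b$, whatever the number of generators. This follows from Cramer's rule and Hadamard's inequality, compare \cite[Ch.~5]{Schrijver}.

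\section{Lie rings of twisted sums}
\label{sec:twisted}

Let $B$ be a dimensionwise free simplicial abelian group, and let $\Pi$ be a finite poset. Assume that in each dimension we are given a decomposition $B=\bigoplus_{\alpha\in\Pi}B_{\alpha}$ such that
\begin{equation}
  \label{eq:twisted-sum}
  s_{i}\,B_{\alpha}\subset B_{\alpha},
  \qquad
  \partial_{i}\,B_{\alpha}\subset\bigoplus_{\beta\le\alpha}B_{\beta}.
\end{equation}
The diagonal components of the face maps turn each $B_{\alpha}$ into a simplicial abelian group. We call $B$ a \newterm{twisted sum} of the $B_{\alpha}$ and write $B^{0}$ for their ordinary direct sum. This is the additive counterpart of an iterated twisted Cartesian product.

For $T\subset\Pi$ let $L_{T}(B)\subset L(B)$ be spanned by those iterated brackets of elements of the $B_{\alpha}$ in which exactly the indices $\alpha\in T$ occur. In each dimension, $L(B)$ is the direct sum of the $L_{T}(B)$. For a family $\TT$ of subsets of $\Pi$ we put
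\begin{equation}
  L_{\TT}(B)=\bigoplus_{T\in\TT}L_{T}(B).
\end{equation}

The next result is our substitute for Shih's twisted tensor product. In the untwisted case it is the connectivity estimate for cross-effects that goes back to Dold--Puppe~\cite{DoldPuppe}.

\begin{proposition}
  \label{thm:twisted}
  Assume that $L_{\TT}(B)$ is a simplicial subgroup of $L(B)$, that each $B_{\alpha}$ is $c_{\alpha}$-connective with $c_{\alpha}\ge0$, and that
  \begin{equation*}
    \sum_{\alpha\in T}c_{\alpha}\ge d\qquad\text{for all $T\in\TT$.}
  \end{equation*}
  Then $C(L_{\TT}(B))$ contracts onto a complex that vanishes in degrees less than $d$. In particular, $L_{\TT}(B)$ is $d$-connective.
\end{proposition}

\begin{proof}
  Choose a strictly increasing function $w$ from $\Pi$ to the positive integers. We give a bracket of elements of $B_{\alpha_{1}}$, \dots, $B_{\alpha_{k}}$ the \newterm{weight} $w(\alpha_{1})+\dots+w(\alpha_{k})$.

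  We begin with the untwisted sum. We can view $L_{T}$ as a functor of free abelian groups indexed by $T$. It is graded by weight, and it vanishes if one argument is zero. The simplicial group $L_{T}(B^{0})$ is the diagonal of the multisimplicial group
  \begin{equation}
    (q_{\alpha})_{\alpha\in T}\mapsto L_{T}\bigl((B_{\alpha,q_{\alpha}})_{\alpha\in T}\bigr).
  \end{equation}
  The iterated Eilenberg--Zilber contraction takes $C(L_{T}(B^{0}))$ to the normalized total complex $C_{T}$ of this multisimplicial group. It preserves weights by naturality.

  The free complex $C(B_{\alpha})$ is the direct sum of a contractible complex and one vanishing below degree $c_{\alpha}$. By the Dold--Kan correspondence, $B_{\alpha}$ has a direct summand $B'_{\alpha}$ that vanishes below dimension $c_{\alpha}$ and whose inclusion is a homotopy equivalence of simplicial abelian groups. The total complex $C'_{T}$ formed from the $B'_{\alpha}$ is a direct summand of $C_{T}$, and for $T\in\TT$ it vanishes below degree $d$. Functors applied dimensionwise preserve homotopies~\cite{Dold}, so the complementary summand is acyclic. Being free and bounded below, it is contractible in each weight.

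  Composing and summing over $T\in\TT$, we obtain a weight-preserving contraction $(f,g,h)$ of $C(L_{\TT}(B^{0}))$ onto $\bigoplus_{T\in\TT}C'_{T}$.

  Since $B$ and $B^{0}$ have the same degeneracy maps, $C(L_{\TT}(B))$ and $C(L_{\TT}(B^{0}))$ agree as graded groups. By~\eqref{eq:twisted-sum} the difference $\delta$ of their differentials strictly lowers the weight. Hence each element is killed by a power of $\delta h$. The perturbation lemma gives a contraction of $C(L_{\TT}(B))$ onto the same graded group $\bigoplus_{T\in\TT}C'_{T}$, now with the twisted differential~\eqref{eq:bpl}.
\end{proof}

\section{A small loop group}
\label{sec:small}

In this section $X$ is a finite, reduced and $c$-connected simplicial set, where $1\le c<n$. We define $m$ by~\eqref{eq:def-m} and set $r=2^{n}$. Note that
\begin{equation}
  \label{eq:m-c-n}
  (m+1)\,c\ge n.
\end{equation}

\subsection{The construction}

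A \newterm{cell} of $X$ is a non-degenerate simplex of positive dimension. For cells $x$ and $y$ we write $y\le x$ if $y$ lies in the simplicial subset generated by $x$. The \newterm{star} of $y$ is the set of all cells $x\ge y$. Any simplex $x$ that is not a degeneration of the base point is a (possibly trivial) degeneration of a unique cell $\bar x$.

Let $E=(\Delta^{m})^{n}$, and let $G$ be the simplicial group for which $G_{q}$ is the free product of copies of $(\Omega X)_{q}$ indexed by $E_{q}$. Thus $G_{q}$ is free on the \newterm{letters}
\begin{equation}
  (x,e),\qquad x\in X_{q+1}\setminus s_{0}X_{q},\quad e=(e_{1},\dots,e_{n})\in E_{q}.
\end{equation}
Simplicial operators act on $x$ according to~\eqref{eq:kan} and on $e$ in the usual way. A contracting homotopy of $E$ shows that the folding map $G\to\Omega X$ is a homotopy equivalence, with homotopies consisting of group homomorphisms. It therefore restricts to homotopy equivalences $\Gamma_{k}G\to\Gamma_{k}\Omega X$.

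We identify the vertices of $\Delta^{m}$ with their degenerations. A set $S$ of letters of the same dimension is called
\begin{enumroman}
\item \newterm{$0$-large} if the cells $\bar x$ with $(x,e)\in S$ cannot be covered by $m$ stars,
\item \newterm{$i$-large}, where $1\le i\le n$, if each of the $m+1$ vertices of $\Delta^{m}$ occurs as the coordinate $e_{i}$ of some $(x,e)\in S$.
\end{enumroman}
It is \newterm{large} if it is $i$-large for some $0\le i\le n$, and \newterm{small} otherwise.

\begin{lemma}
  \label{thm:ideal}
  For $0\le i\le n$, the words with $i$-large support span a simplicial two-sided ideal in $\Z[G]/I^{r+1}$.
\end{lemma}

\begin{proof}
  Supersets of $i$-large sets are $i$-large, so we have an ideal in each dimension. Let $\theta$ be a face or degeneracy map. It sends a letter $(x,e)$ to a product of letters $(x',\theta e)$ with $\bar x'\le\bar x$ and their inverses. Hence it sends $(x,e)-1$ to a linear combination of non-empty words in such letters.

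  A word with support $S$ is therefore mapped to a combination of words whose supports $S'$ contain, for each $(x,e)\in S$, some $(x',\theta e)$ with $\bar x'\le\bar x$. A star containing $\bar x'$ contains $\bar x$. Moreover, if $e_{i}$ is a vertex, then $\theta e_{i}$ is the same vertex. Thus $S'$ is $i$-large whenever $S$ is.
\end{proof}

Let $\fm$ be the quotient of $I/I^{r+1}$ by all words with large support. We define
\begin{equation}
  \bar G=\text{image of $G$ in the simplicial group $1+\fm$}.
\end{equation}

For $q\le n$ there are at most $2^{n+1}(m+1)^{n(n+1)}$ letters of dimension $q$ belonging to a given cell. If $X$ has $N_{0}$ cells and each star has at most $\sigma$ elements, then it follows that
\begin{equation}
  \label{eq:rank}
  \operatorname{rank}\fm_{q}\le N_{0}^{m}\cdot r\,\bigl(m\,\sigma\,2^{n+1}(m+1)^{n(n+1)}\bigr)^{r}.
\end{equation}

\subsection{Connectivity}

The abelianization of $G$ is $B=A\otimes\Z[\Delta^{m}]^{\otimes n}$, where $A=(\Omega X)^{\mathrm{ab}}$ is $c$-connective. In each dimension, $L(B)$ is the direct sum of the subgroups $L_{S}$ spanned by the brackets of letters with support $S$. Let $J_{i}$ be the sum of the $L_{S}$ over all $i$-large $S$. As in Lemma~\ref{thm:ideal}, this is a simplicial subgroup.

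\begin{proposition}
  \label{thm:J}
  The simplicial abelian group $J=J_{0}+J_{1}+\dots+J_{n}$ is $n$-connective.
\end{proposition}

\begin{proof}
  It is convenient to write $J_{n+1}=J_{0}$. It suffices to show that
  \begin{equation}
    Q_{i}=J_{i+1}\bigm/\bigl(J_{i+1}\cap(J_{1}+\dots+J_{i})\bigr)
  \end{equation}
  is $n$-connective for $0\le i\le n$, because these are the successive quotients of a filtration of $J$.

  Fix $i$. For a sequence $U=(U_{1},\dots,U_{i})$ of non-empty sets of vertices of $\Delta^{m}$, let $B_{U}$ be the quotient of $B$ by all letters $(x,e)$ with $e_{j}\in U_{j}$ for some $j\le i$. That is,
  \begin{equation}
    \label{eq:BU}
    B_{U}=A\otimes\bigotimes_{j=1}^{i}\bigl(\Z[\Delta^{m}]/\Z[U_{j}]\bigr)\otimes\Z[\Delta^{m}]^{\otimes(n-i)}.
  \end{equation}
  Each of the $i$ middle factors is $1$-connective. Let $K_{U}$ be the image of $J_{i+1}$ in $L(B_{U})$, and let $K^{p}$ be the direct sum of the $K_{U}$ with $\sum_{j}(|U_{j}|-1)=p$. The alternating sums of the projections that enlarge one $U_{j}$ by one vertex turn $K^{*}$ into a complex of simplicial abelian groups. We claim that it yields an exact sequence
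  \begin{equation}
    \label{eq:resolution}
    0\to Q_{i}\to K^{0}\to K^{1}\to\dots\to K^{mi}\to0.
  \end{equation}

  In a fixed simplicial dimension, $K^{*}$ splits according to the supports $S$ occurring in $J_{i+1}$. Let $W_{j}$ be the set of vertices that do not occur as the coordinate $e_{j}$ of a letter in $S$. The summand $L_{S}$ survives in $K_{U}$ if $U_{j}\subset W_{j}$ for all $j\le i$, and it is killed otherwise. Its contribution to $K^{*}$ is therefore the tensor product of $L_{S}$ with the cochain complexes of the full simplices on $W_{1}$, \dots, $W_{i}$. This is zero if some $W_{j}$ is empty, which means that $S$ is $j$-large. Otherwise its cohomology is $L_{S}$, placed in degree $0$. This proves the claim.

  By~\eqref{eq:resolution}, $Q_{i}$ is $(d-mi)$-connective if all $K_{U}$ are $d$-connective. We now write $B_{U}$ as a twisted sum and apply Proposition~\ref{thm:twisted}.

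  Assume first that $i<n$. For a vertex $v$ of $\Delta^{m}$, let $B_{v}\subset B_{U}$ be spanned by the letters with $e_{i+1}=v$. Let $B_{\infty}$ be spanned by the remaining letters. This is a twisted sum for the order given by $v<\infty$ for all $v$. Each $B_{v}$ is $(c+i)$-connective by~\eqref{eq:BU}, and we take $c_{\infty}=0$. Moreover, $K_{U}=L_{\TT}(B_{U})$, where $\TT$ consists of the sets containing all $m+1$ vertices. Hence the connectivity of $Q_{i}$ is at least
  \begin{equation}
    (m+1)(c+i)-mi=(m+1)\,c+i\ge n
  \end{equation}
  by~\eqref{eq:m-c-n}.

  Now let $i=n$. For a cell $y$, let $B_{y}\subset B_{U}$ be spanned by the letters $(x,e)$ with $\bar x=y$. This is a twisted sum indexed by the poset of cells. Each $B_{y}$ is the tensor product of a dimensionwise free simplicial abelian group with the $n$ middle factors in~\eqref{eq:BU}, so it is $n$-connective. This time $K_{U}=L_{\TT}(B_{U})$, where $\TT$ consists of the sets of cells that cannot be covered by $m$ stars. Such a set has at least $m+1$ elements because each cell lies in its own star. Hence the connectivity of $Q_{n}$ is at least $(m+1)\,n-mn=n$.
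\end{proof}

\begin{theorem}
  \label{thm:model}
  The kernel of $G\to\bar G$ is $n$-connective. For any pointed simplicial set $Y$ of dimension less than $n$ there is an isomorphism between the groups of pointed homotopy classes
  \begin{equation*}
    [Y,\bar G]\cong\bigl[\Sigma|Y|,|X|\bigr].
  \end{equation*}
\end{theorem}

\begin{proof}
  The kernel $R$ contains $\Gamma_{r+1}G$, which is $n$-connective by~\eqref{eq:curtis}. For $k\le r$ we claim that
  \begin{equation}
    \label{eq:gr-R}
    (R\cap\Gamma_{k}G)\bigm/(R\cap\Gamma_{k+1}G)=J\cap L^{k}(B).
  \end{equation}
  If $g\in R\cap\Gamma_{k}G$, then $g-1$ involves only words with large support. Hence so does its component of length $k$, which is the class of $g$ in $L^{k}(B)$. Conversely, let $g$ be an iterated commutator of $k$ letters with large support $S$. It becomes trivial if any letter of $S$ is set equal to $1$. Hence each word occurring in $g-1$ contains all letters of $S$, so that $g\in R$. The classes of these commutators span $J\cap L^{k}(B)$.

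  The right-hand side of~\eqref{eq:gr-R} is a direct summand of $J$, hence $n$-connective by Proposition~\ref{thm:J}. It follows that $R$ is $n$-connective. The map $G\to\bar G$ is thus $n$-connected and induces a bijection $[Y,G]\to[Y,\bar G]$. Since $G\simeq\Omega X$ as simplicial groups, this gives the second statement.
\end{proof}

\section{Computing in nilpotent groups}
\label{sec:nilpotent}

One usually computes in a nilpotent group by descending a central series and solving a linear system at each step \cite[Ch.~9]{Sims}. Each step may multiply the number of digits by the size of the system, which would put the nilpotency class into the exponent. We avoid this by reducing all intermediate results modulo a lattice that is computed in advance.

A \newterm{word algebra} of rank $M$ and length $r$ is a ring $\fm$ without unit, together with a $\Z$-basis of $M$ elements having lengths in $\{1,\dots,r\}$. The product of two basis elements is required to be zero or a basis element whose length is the sum of the two lengths. The rings $\fm_{q}$ of the previous section are examples, as are their finite products.

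Let $F_{k}\subset\fm\otimes\Q$ be spanned by the basis elements of length at least $k$. The maps $\exp$ and $\log$ are inverse bijections between $F_{1}$ and $1+F_{1}$. The $\ell^{1}$-norm is submultiplicative, and the binomial series gives
\begin{equation}
  \label{eq:norm}
  \Bigl\|\prod_{j}(1+x_{j})^{e_{j}}\Bigr\|\le\sum_{i=0}^{r}\Bigl(\sum_{j}|e_{j}|\,\|x_{j}\|\Bigr)^{i}
\end{equation}
for $x_{j}\in\fm$ and $e_{j}\in\Z$. Such products can therefore be evaluated in time polynomial in $r$ and the size of the data, with the $e_{j}$ written in binary.

The following lemma is of a well-known kind, compare \cite[Ch.~6]{Segal}. We include a proof because we need the constant to be independent of $M$. Set
\begin{equation}
  D_{0}=(r!)^{3},\qquad D=D_{0}^{\,r(r+1)}.
\end{equation}

\begin{lemma}
  \label{thm:lattice}
  Let $H\subset1+F_{1}$ be the group generated by $g_{1}$, \dots, $g_{p}$, and let $\Lambda$ be the Lie ring generated by the elements $\lambda_{j}=\log g_{j}$. Then
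  \begin{equation*}
    D\,\Lambda\subset\log H\subset D_{0}^{-1}\Lambda.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\Lambda_{k}$ be the span of the brackets of length $k$ in the $\lambda_{j}$, and write $\Lambda_{\ge k}=\Lambda_{k}+\dots+\Lambda_{r}$. For the moment we treat the $\lambda_{j}$ as non-commuting variables. The series whose coefficients in degree $k$ lie in $\frac{1}{k!}\Z$ form a ring. It contains any product $w$ of the series $\exp(\pm\lambda_{j})$. Up to degree $r$, the coefficients of the Lie series $\log w$ therefore lie in $(r!)^{-2}\Z$. By the Dynkin--Specht--Wever lemma, its component of degree $k$ lies in $D_{0}^{-1}\Lambda_{k}$. This proves the second inclusion. It also shows that up to degree $r$ the Campbell--Hausdorff series is $D_{0}^{-1}$ times an integral combination of brackets.

  Put $a_{k}=D_{0}^{(r+1)(r+1-k)}$, so that $a_{1}=D$. We prove $\exp(a_{k}\Lambda_{\ge k})\subset H$ by descending induction, the case $k=r+1$ being trivial. Let $x\in\Lambda_{\ge k}$. Taking a suitable product of commutators of length $k$ and their inverses, we find a $y\in\log H$ with $y-x\in D_{0}^{-1}\Lambda_{\ge k+1}$. The Campbell--Hausdorff formula gives
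  \begin{equation}
    \log\bigl(\exp(-a_{k}y)\exp(a_{k}x)\bigr)\in a_{k}\,D_{0}^{-r-1}\Lambda_{\ge k+1}=a_{k+1}\Lambda_{\ge k+1}.
  \end{equation}
  Hence $\exp(a_{k}x)\in H$ by induction.
\end{proof}

Let $K\subset1+\fm$ be a subgroup. The map $g\mapsto g-1$ induces a homomorphism from $K\cap(1+F_{k})$ to $F_{k}/F_{k+1}$. A \newterm{standard sequence} for $K$ consists, for $k=1$, \dots, $r$ in this order, of elements mapping to a basis of the image. It has at most $M$ terms. Each element of $K$ is uniquely an ordered product of their powers. The relations that express the commutators of the terms in this form present $K$, see \cite[Sec.~9.4]{Sims}.

\begin{proposition}
  \label{thm:nilpotent}
  Assume that we are given a word algebra $\fm$ of length $r\ge2$, generators of a subgroup $H\subset1+\fm$, and linear equations defining a $\Q$-subalgebra $\fs\subset F_{1}$. Let $K=H\cap(1+\fs)$. The following can be computed in time $r^{O(r)}\nu^{O(1)}$, where $\nu$ is the total size of the input:
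  \begin{enumroman}
  \item a standard sequence for $K$,
  \item given also a list of elements of $K$, the isomorphism type of the quotient of $K^{\mathrm{ab}}$ by their classes.
  \end{enumroman}
\end{proposition}

\begin{proof}
  In this proof, ``polynomial'' means bounded by $(r\nu)^{O(1)}$. For a $\Q$-subalgebra $\fa\subset F_{1}$ we write
  \begin{equation}
    H(\fa)=H\cap(1+\fa),\qquad\Lambda(\fa)=\Lambda\cap\fa,
  \end{equation}
  with $\Lambda$ as in Lemma~\ref{thm:lattice}. We will only use the subalgebras
  \begin{equation}
    \fa_{j,k}=(\fs+F_{j})\cap F_{k},\qquad 1\le j,k\le r+1.
  \end{equation}

  \emph{The lattices.} The lattice $(r!)^{k}\Lambda_{k}\subset\fm$ is generated by vectors of polynomial height, so its Hermite basis has polynomial height. We can thus compute these bases successively from $\Lambda_{k+1}=[\Lambda_{1},\Lambda_{k}]$ in polynomial time. From them we get a basis of $\Lambda$, and from this one a basis of each $\Lambda(\fa_{j,k})$, again in polynomial time.

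  \emph{Reduction.} Let $\fa$ be one of the $\fa_{j,k}$, and let $(u_{l})$ be the basis of $\Lambda(\fa)$ just computed. By Lemma~\ref{thm:lattice} the elements $\exp(Du_{l})$ lie in $H(\fa)$. By the same lemma, the group they generate contains $\exp(D^{2}\Lambda(\fa))$. If $\exp(x)\in H(\fa)$, then $x\in D^{-1}\Lambda(\fa)$. For $y\in D^{r+2}\Lambda(\fa)$ we have
  \begin{equation}
    \log\bigl(\exp(-x)\exp(x+y)\bigr)\in D^{2}\Lambda(\fa),
  \end{equation}
  because the left-hand side is $D^{-1}$ times an integral combination of brackets in $x$ and $y$ of length at most $r$, each containing $y$.

  Given a finite set $P\subset H(\fa)$, we replace each $\exp(x)\in P$ by the element $\exp(x+y)$ for which the coordinates of $x+y$ with respect to $(u_{l})$ lie in $[0,D^{r+2})$. We also adjoin the $\exp(Du_{l})$. The resulting \newterm{reduced} set lies in $H(\fa)$, and the group it generates contains $P$. The heights of its elements satisfy a polynomial bound that does not depend on $P$.

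  \emph{Part} (i). Put $H_{j}=H(\fa_{j,1})$, so that $H_{1}=H$ and $H_{r+1}=K$. Given generators of $H_{j}$, we construct a standard sequence for $H_{j+1}$ by descending the chain
  \begin{equation}
    \label{eq:chain}
    \fa_{j,1}\supset\fa_{j+1,1}\supset\fa_{j+1,2}\supset\dots\supset\fa_{j+1,r+1}=0.
  \end{equation}
  If $\fa\supset\fa'$ are consecutive terms, then $\fa'$ contains both $\fa\,\fa_{j,1}$ and $\fa_{j,1}\,\fa$. Hence $H(\fa)$ is normal in $H_{j}$, and
  \begin{equation}
    \chi\colon H(\fa)\to\fa/\fa',\qquad g\mapsto g-1
  \end{equation}
  is a homomorphism with kernel $H(\fa')$ that is invariant under conjugation by $H_{j}$.

  Assume that $H(\fa)$ is the normal closure of a set $P$ in $H_{j}$. At the start of the chain, $P$ is the given generating set. We first reduce $P$. Since $\chi(P)$ generates the image of $\chi$, linear algebra yields products $h_{1}$, \dots, $h_{t}$ of powers of elements of $P$ that map to a basis of this image. For each $g\in P$ it also yields an element $g'=g\,h_{1}^{e_{1}}\cdots h_{t}^{e_{t}}$ of $\ker\chi$. Let $P'$ consist of these $g'$ and of the commutators of the $h_{i}$ with the generators of $H_{j}$. Modulo the normal closure of $P'$, the group $H(\fa)$ is generated by the central elements $h_{i}$, whose images under $\chi$ are independent. This normal closure is therefore $H(\fa')$, and we continue with $P'$. The elements $h_{i}$ found in the last $r$ steps of~\eqref{eq:chain} form a standard sequence for $H_{j+1}$.

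  There are $r(r+1)$ steps altogether. If $H$ was given by $p$ generators, then each step enlarges $P$ by at most $M+M\max(p,M)$ elements. The $h_{i}$ and the $g'$ are computed from a reduced set, so their heights obey one polynomial bound for all steps. The same then holds for the generators of the $H_{j}$ and for the commutators. Hence the total time is polynomial.

  \emph{Part} (ii). We need the exponents, with respect to the standard sequence, of the listed elements and of the commutators of terms of the sequence. They are found for $k=1$, \dots, $r$ in turn, by solving a linear system in $F_{k}/F_{k+1}$ and dividing by the corresponding product of powers. The matrix of the system has polynomial size and full column rank. By Cramer's rule, the height of the solution exceeds that of the right-hand side only by a polynomial \emph{summand}. By~\eqref{eq:norm}, one step thus turns height $b$ into height $O(rb)+(r\nu)^{O(1)}$. All heights are therefore bounded by $r^{O(r)}\nu^{O(1)}$. The exponent vectors form a relation matrix for the group in question, and we compute its Smith normal form.
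\end{proof}

\section{The algorithm}
\label{sec:algor}
\label{sec:algorithm}

To make use of the estimate~\eqref{eq:rank} we need a model with small stars.

\begin{lemma}
  \label{thm:stars}
  Let $n\ge2$, and let $X$ be a connected simplicial complex of dimension at most $n+1$ with $N$ simplices. In time $n^{O(n)}N^{O(1)}$ one can construct a homotopy equivalent reduced simplicial set with $n^{O(n)}N^{2}$ cells, each of whose stars has $n^{O(n)}$ elements.
\end{lemma}

\begin{proof}
  The barycentric subdivision $X'$ has $n^{O(n)}N$ simplices. Its vertices carry the colours $0$, \dots, $n+1$, and the vertices of a simplex have distinct colours. Let $\mathbb{T}$ be a rooted binary tree of the least depth $l\ge1$ that allows us to assign distinct leaves to the vertices of $X'$. We view $\mathbb{T}$ as a simplicial set by orienting its edges.

  For a simplex $\rho$ of $X'$ and a colour $i$, let $I_{\rho,i}\subset\mathbb{T}$ be the path from the root to the vertex of $\rho$ of colour $i$. If $\rho$ has no such vertex, let it be the root. For a vertex $v$ of colour $i$, define
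  \begin{equation}
    Z_{v}=\Bigl\{\,t\in\bigcup_{\rho}I_{\rho,0}\times\dots\times I_{\rho,n+1}\Bigm|t_{i}=v\,\Bigr\}\subset\mathbb{T}^{n+2},
  \end{equation}
  and let $Z$ be the union of the simplicial subsets $Z_{v}$.

  Let $V$ be a non-empty set of vertices. The intersection of the $Z_{v}$ with $v\in V$ is non-empty if and only if $V$ is contained in some $\rho$, that is, if $V$ is a simplex. In this case its realization is contractible: move all coordinates whose colours do not occur in $V$ towards the root. By the nerve theorem, $Z\simeq X'$.

  Each product of paths consists of at most $l^{n+2}\le n^{O(n)}2^{l}$ cubes, and a cube has $n^{O(n)}$ non-degenerate simplices. So $Z$ has $n^{O(n)}N^{2}$ non-degenerate simplices. A vertex of $\mathbb{T}^{n+2}$ lies in at most $3^{n+2}$ maximal cubes, hence in $n^{O(n)}$ non-degenerate simplices. Finally, we collapse a maximal tree in $Z$, which does not enlarge the star of any remaining cell.
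\end{proof}

\begin{theorem}
  \label{thm:maps}
  Let $1\le c<n$. Let $X$ be a $c$-connected simplicial complex with $N$ simplices, and let $Y$ be a pointed simplicial complex of dimension less than $n$ with $N'$ simplices. The abelianization of $[\Sigma Y,X]$ can be computed in time
  \begin{equation*}
    2^{2^{O(n)}}\,(N^{m}N')^{O(1)}.
  \end{equation*}
\end{theorem}

\begin{proof}
  Passing to the $(n+1)$-skeleton of $X$ changes neither the group in question nor the fact that $X$ is $c$-connected. We apply Lemma~\ref{thm:stars} and form the simplicial ring $\fm$ and the group $\bar G$ of Section~\ref{sec:small} in dimensions $q\le n$. By~\eqref{eq:rank}, each $\fm_{q}$ has rank at most $2^{2^{O(n)}}N^{2m}$. We list its basis by running through all choices of $m$ stars, and we get the matrices of the face and degeneracy maps by expanding~\eqref{eq:kan}. The group $\bar G_{q}$ is generated by the images of the letters. By Theorem~\ref{thm:model} it remains to compute $[Y,\bar G]^{\mathrm{ab}}$.

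  We order the vertices of $Y$ and let $W$ denote either the simplicial set $Y$ or its reduced cone $Y\wedge\Delta^{1}$. A pointed simplicial map $W\to\bar G$ is a family of elements $g_{y}\in\bar G_{\dim y}$, indexed by the non-degenerate simplices $y\ne*$, such that
  \begin{equation}
    \label{eq:maps}
    \partial_{i}\,g_{y}=s\,g_{z}
  \end{equation}
  whenever $\partial_{i}y=s\,z$ for a non-degenerate $z$ and a (possibly empty) composition $s$ of degeneracy maps. Here $g_{*}=1$.

  All simplicial operators on $\fm$ are ring homomorphisms. In terms of the elements $g_{y}-1$, the equations~\eqref{eq:maps} are therefore linear, and they define a subalgebra $\fs$ of $\prod_{y}\fm_{\dim y}\otimes\Q$. The group of pointed maps $W\to\bar G$ is $H\cap(1+\fs)$ for $H=\prod_{y}\bar G_{\dim y}$.

  We apply Proposition~\ref{thm:nilpotent}\,(i) to the cone and restrict the resulting maps to $Y$. Since $\bar G$ is a Kan complex, these restrictions generate the normal subgroup of null-homotopic maps. Proposition~\ref{thm:nilpotent}\,(ii) for $W=Y$ then gives $[Y,\bar G]^{\mathrm{ab}}$. The proposition has been used only twice, and $r^{O(r)}=2^{2^{O(n)}}$. This proves the time bound.
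\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $Y=\partial\Delta^{i}$ in Theorem~\ref{thm:maps} for $2\le i\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
  The suspension of a complex with $N$ simplices has $3N+2$ simplices. By the Freudenthal theorem,
  \begin{equation}
    \pi_{n}^{s}(X)=\pi_{2n+2}(\Sigma^{n+2}X)
    \qquad\text{and}\qquad
    [Y,X]=[\Sigma Y,\Sigma X]
  \end{equation}
  under the respective hypotheses. In both cases the new target is $(n+1)$-connected, and the new source has dimension at most $2n+2$. Since $\lfloor(2n+1)/(n+1)\rfloor=1$, Theorem~\ref{thm:maps} applies with $m=1$.
\end{proof}

\section{The lower bound}
\label{sec:lower}

We finally show how homotopy groups count cliques. Like Anick and Matou\v{s}ek, we rely on the following formula of Lemaire and Roos \cite{Lemaire}, \cite{Roos}, see also~\cite{Anick:1982}.

Let $X$ be obtained from a wedge of $a$ spheres $S^{c+1}$ by attaching $b$ cells of dimension $2c+2$. The rational loop space homology of the wedge is a free algebra on $a$ generators of degree $c$. Let $A(t)$ be the Hilbert series of its quotient by the Hurewicz images of the adjoints of the attaching maps. Then the Poincar\'e series $P(t)$ of $H_{*}(\Omega X;\Q)$ satisfies
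\begin{equation}
  \label{eq:lemaire}
  \frac{1}{P(t)}=\frac{1+t}{A(t)}-t\,\bigl(1-a\,t^{c}+b\,t^{2c}\bigr).
\end{equation}

For a graph $\mathcal{G}$ on the vertices $1$, \dots, $a$, let $X_{\mathcal{G}}\subset(S^{c+1})^{a}$ be the union of the coordinate spheres $S_{i}$ and of the products $S_{i}\times S_{j}$ for all edges $ij$. It is $c$-connected and of dimension at most $2c+2$. We triangulate $S^{c+1}$ as the ordered complex $\partial\Delta^{c+2}$ and use product triangulations. For fixed $c$, the number of simplices of $X_{\mathcal{G}}$ is then at most a constant times $a^{2}$.

\begin{lemma}
  \label{thm:cliques}
  Fix $1\le c<n$. The number of $m$-cliques in $\mathcal{G}$ can be computed from $a$, the number $b$ of edges and the ranks of $\pi_{2}(X_{\mathcal{G}})$, \dots, $\pi_{n}(X_{\mathcal{G}})$ by a bounded number of arithmetic operations.
\end{lemma}

\begin{proof}
  The top cell of $S_{i}\times S_{j}$ is attached by a Whitehead product. Hence $A(t)$ is the Hilbert series of the algebra with generators $v_{1}$, \dots, $v_{a}$ of degree $c$ and relations $v_{i}v_{j}=(-1)^{c}v_{j}v_{i}$ for all edges $ij$. By the formula of Cartier--Foata and Fr\"oberg \cite{CartierFoata}, \cite{Froberg},
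  \begin{equation}
    \label{eq:cliques}
    \frac{1}{A(t)}=\sum_{k\ge0}(-1)^{k}\,\omega_{k}\,t^{ck},
  \end{equation}
  where $\omega_{k}$ is the number of $k$-cliques. Writing $\rho_{i}$ for the rank of $\pi_{i+1}(X_{\mathcal{G}})$, we have by the Milnor--Moore theorem
  \begin{equation}
    P(t)=\prod_{\text{$i$ odd}}(1+t^{i})^{\rho_{i}}\prod_{\text{$i>0$ even}}(1-t^{i})^{-\rho_{i}}.
  \end{equation}
  The given ranks thus determine $P(t)$ modulo $t^{n}$, and by~\eqref{eq:lemaire} also the series~\eqref{eq:cliques} modulo $t^{n}$. Since $cm<n$, we can read off $\omega_{m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
  By~\cite{IPZ}, ETH implies that for some $\epsilon>0$ the $3$-colourability of graphs with $v$ vertices cannot be decided in time $O(2^{\epsilon v})$. We use the standard reduction to the clique problem, compare~\cite{CHKX}.

  Divide the $v$ vertices into $m$ blocks of size at most $\lceil v/m\rceil$. The vertices of $\mathcal{G}$ are the proper $3$-colourings of the individual blocks. Two colourings of different blocks are adjacent if their union is proper. The original graph is $3$-colourable if and only if $\mathcal{G}$ has an $m$-clique, and $\mathcal{G}$ has $a\le m\,3^{\lceil v/m\rceil}$ vertices.

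  By Lemma~\ref{thm:cliques}, an algorithm as in the statement allows us to decide $3$-colourability in time $3^{2ev/m}$ times a polynomial in $v$. As $2\log_{2}3<4$, this forces $e\ge\epsilon m/4$. We may therefore take $\gamma=\epsilon/4$.
\end{proof}

In particular, ETH rules out a running time $f(n)\,N^{o(n)}$ for computing $\pi_{n}(X)$, whatever the function $f$, even for simply connected complexes of dimension $4$. We do not claim that the factor $2^{2^{O(n)}}$ in Theorem~\ref{thm:main} is optimal.

\end{document}
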